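\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sv}{\mathsf v}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Arnold diffusion for the cubic NLS]{Arnold diffusion along the quasi-periodic tori of the cubic Schr\"odinger equation}
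\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold diffusion for the completely resonant cubic NLS on $\T^d$, $d\ge2$, with no external parameter and no added perturbation. For every finite set of Fourier modes without right triangles, and every path of actions which preserves the four classical integrals of the normal form, there are small solutions which follow the path in an analytic norm. On a Baire generic flat torus of dimension $d\geq3$ we deduce a quasi-ergodic theorem at small amplitude: any two states with the same mass, momentum and kinetic energy are approximately joined by a solution.

\noindent MSC: 37K55, 37J40, 35Q55.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the drift of the actions of small solutions of the completely resonant NLS on $\T^d=(\R/2\pi\Z)^d$, $d\ge 2$:
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm|u|^2u+\mathcal R(|u|^2)u .
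\end{equation}
Here $\mathcal R$ is real analytic and $\mathcal R(0)=\mathcal R'(0)=0$; the main case is $\mathcal R=0$. The phase space is the algebra $\cX$ with norm
\[
\|u\|^2=\sum_{k\in\Z^d}|u_k|^2e^{2a|k|}(1+|k|)^{2m},\qquad a\ge0,\quad m>d/2 ,
\]
so both Sobolev and analytic norms are allowed.

A \emph{right triangle} is a triple of distinct points forming a right angle. Let $S\subset\Z^d$ be a finite set which contains none. On the modes in $S$ the Birkhoff normal form of \eqref{nls} is integrable, with invariant tori
\[
\cT(\xi)=\{u:\ |u_j|^2=\xi_j\ \text{ for } j\in S,\ \ u_k=0\ \text{ for } k\notin S\},\qquad \xi\in[0,\infty)^S .
\]
M.~Procesi and C.~Procesi \cite{PP2,PP3} proved that, for generic $S$ and small $\e$, a positive measure family of the tori $\e\cT(\xi)$ persists as reducible KAM tori of \eqref{nls}, some of them linearly stable (see also \cite{W}). Their generic sets contain no right triangles.

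The counterpart of a KAM theorem is Arnold's question: can a solution travel along the family, from one torus to a distant one? The normal form imposes four constraints, namely the conservation of
\begin{equation}\label{inv}
M=\sum_j\xi_j,\qquad P=\sum_j j\,\xi_j,\qquad K=\sum_j|j|^2\xi_j,\qquad Q=\sum_j\xi_j^2 .
\end{equation}
We show that there is no other.

\begin{theorem}\label{main}
Let $d\ge2$ and let $S\subset\Z^d$ be a finite set without right triangles. Let $\xi:[0,1]\to[0,\infty)^S$ be a continuous path along which $M,P,K,Q$ are constant. Let $v_0\in\cT(\xi(0))$, $v_1\in\cT(\xi(1))$ and $\delta>0$. For all sufficiently small $\e>0$ there are a solution $u\in C([0,T],\cX)$ of \eqref{nls} and a nondecreasing map $s$ of $[0,T]$ onto $[0,1]$ such that
\[
\|u(0)-\e v_0\|<\delta\e,\qquad \|u(T)-\e v_1\|<\delta\e,
\]
\[
\dist\big(u(t),\e\cT(\xi(s(t)))\big)<\delta\e\qquad\text{for } 0\le t\le T .
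\]
\end{theorem}

The level sets of \eqref{inv} are pieces of spheres, typically of dimension $|S|-d-3$. Subsets of a line are allowed as $S$. Thus the actions of small one-dimensional solutions, which solve an integrable equation when $\mathcal R=0$, also drift under transverse perturbations. Since the path may activate new modes, we obtain a transfer of a fixed part of the energy to arbitrarily high frequency.

\begin{corollary}\label{cor}
Let $S$ be as above and $\xi\in(0,\infty)^S$. Assume that $1,j_1,\dots,j_d,|j|^2,\xi_j$ are linearly independent functions of $j\in S$. There is $c>0$ with the following property. For all $v_0\in\cT(\xi)$, all $\delta,N>0$ and all small $\e$, some solution of \eqref{nls} with $\|u(0)-\e v_0\|<\delta\e$ satisfies $\sum_{|k|\ge N}|k|^2|u_k(T)|^2\ge c\e^2$ at a later time $T$.
\end{corollary}

On a generic flat torus both the restriction on the support and the constraint $Q$ disappear. For a positive definite quadratic form $g$ set $\Delta_ge^{ik\cdot x}=-g(k)e^{ik\cdot x}$.

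\begin{theorem}\label{ergodic}
Let $d\ge3$. For a residual set of positive definite forms $g$, equation \eqref{nls} with $\Delta_g$ in place of $\Delta$ has the following property. Let $v_0,v_1\in\cX$ have the same values of $\sum|v_k|^2$, $\sum k|v_k|^2$ and $\sum g(k)|v_k|^2$, and let $\delta>0$. Then there are arbitrarily small $\e>0$ for which some solution satisfies $\|u(0)-\e v_0\|<\delta\e$ and $\|u(T)-\e v_1\|<\delta\e$ at some $T>0$.
\end{theorem}

The hypothesis on $v_0,v_1$ is necessary, by conservation of mass, momentum and energy.

Instability for \eqref{nls} has mostly been studied through the growth of Sobolev norms, following Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and Guardia and Kaloshin \cite{GK}. Growth near plane waves and near finite gap tori was obtained in \cite{H,GHHMP}, and Chen \cite{Ch} has recently constructed solutions whose $H^s$ norm tends to infinity. In these works the exchange takes place among modes designed for the purpose. The same is true of the transition chains of \cite{GGMP} for wave, beam and Hartree equations. Giuliani and Guardia \cite{GG} proved Arnold diffusion for suitably coupled infinite lattices, as a step towards PDEs. In Theorem \ref{main} the equation, the modes and the path are all given in advance.

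The dynamical mechanism is Arnold's \cite{A}: a chain of whiskered tori, for a perturbation which vanishes on the tori. We follow a prescribed path by small homoclinic jumps, as in the scattering map approach of \cite{DLS,GLS}. The difficulty is that we have no perturbation to choose, and the modes of $S$ do not interact at all in the normal form. We therefore build the perturbation out of further Fourier modes of small amplitude. We use the closed sets and symmetric subspaces of \cite{CKSTT}, and the two kinds of linear coupling which are the black and red edges of \cite{PP1}. The new ingredient is a finite set of modes in which black edges form cycles that realize \emph{every} resonance of $S$. Red edges make these cycles hyperbolic, so that they are empty again after each jump.

The results have the following limits. The leading nonlinearity is cubic, whereas \cite{PP3} treats all degrees. The amplitude $\e$ is chosen after $\delta$, so we do not prove Lyapunov instability of a fixed KAM torus of \eqref{nls}. We have $T=O(\e^{-2})$, but no estimate of the dependence on $\delta$. Whether $Q$ can drift on the standard torus over longer times remains open.

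In \S\ref{ham} we reduce everything to Theorem \ref{res} on the normal form. The set of modes is described in \S\ref{props}, used in \S\ref{dyn} and constructed in \S\ref{geo}.

\section{The Hamiltonian formalism}\label{ham}

Let $A$ be a positive definite symmetric integer matrix. From now on lengths, right angles and the function $K$ refer to $\langle k,l\rangle=k^tAl$. Given a real quadratic form $\eta$, the \emph{resonant system} is
\begin{equation}\label{rs}
i\dot U_k=\eta(k)U_k+\sum_{\substack{k_1-k_2+k_3=k\\ \langle k_1-k_2,k_3-k_2\rangle=0}}U_{k_1}\bar U_{k_2}U_{k_3}.
\end{equation}
We use the same letter for a quadratic form, its bilinear form and its matrix.

\begin{definition}\label{adm}
The pair $(A,\eta)$ is \emph{admissible} if $A$ has rank at least $2$ modulo every prime, and either $\eta=0$, or $d\ge3$ and $\eta$ is a real multiple of a rational form $\eta_0$ such that $A^{-1}\eta_0$ has simple spectrum.
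\end{definition}

\begin{theorem}\label{res}
Let $(A,\eta)$ be admissible and let $S$ be finite and without right triangles. Let $\xi:[0,1]\to[0,\infty)^S$ be continuous, with $M,P,K$ and $\sum_j(\xi_j-\eta(j))^2$ constant. Let $v_i\in\cT(\xi(i))$, $i=0,1$, and $\delta>0$. There are a solution $U$ of \eqref{rs} with finite support and a nondecreasing map $s$ of an interval $[0,T]$ onto $[0,1]$ such that
\[
\|U(0)-v_0\|<\delta,\qquad\|U(T)-v_1\|<\delta,\qquad \dist\big(U(t),\cT(\xi(s(t)))\big)<\delta .
\]
\end{theorem}

The conditions on $\xi$ are also necessary here, because \eqref{rs} conserves $M,P,K$ and its Hamiltonian, which equals $\sum\eta(j)\xi_j+M^2-Q/2$ on $\cT(\xi)$.

\begin{lemma}\label{avg}
Let $U$ be a solution of \eqref{rs} with finite support, let $g_0$ be a positive multiple of $A$, and let $g=g_0+\e^2\eta$. Set $u^0_k(t)=\e e^{-ig_0(k)t}U_k(\e^2t)$. For each $T$ and small $\e$, the solution of \eqref{nls}, with $\Delta_g$, the sign $+$ and datum $u^0(0)$, exists on $[0,T\e^{-2}]$ and satisfies $\|u-u^0\|=O(\e^3)$ there.
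\end{lemma}
\begin{proof}
The function $u^0$ solves the equation up to $O(\e^5)$ and finitely many terms $\e^3e^{ik\cdot x-ig_0(k)t}e^{i\Omega t}b(\e^2t)$, with $b$ smooth and $\Omega=2g_0(k_1-k_2,k_3-k_2)\ne0$. A finitely supported corrector of size $O(\e^3)$ removes these terms up to $O(\e^5)$. The linear flow is isometric, and the nonlinearity has Lipschitz constant $O(\e^2)$ on balls of radius $O(\e)$. Gronwall's lemma concludes the proof.
\end{proof}

For the sign $-$ one uses $\bar U$ and $g_0-\e^2\eta$. The factors $e^{-ig_0(k)t}$ have a common period, so we can make them all equal to $1$ at the final time by increasing that time by $O(1)$.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{res} with $A=\mathrm{Id}$, $\eta=0$, and then Lemma \ref{avg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $k\notin S$ with $|k|\ge N$ such that $S\cup\{k\}$ has no right triangle, and put $\xi_k(s)=2cs|k|^{-2}$. This changes \eqref{inv} by $O(c)$, uniformly in $k$. The map $(M,P,K,Q)$ on $\R^S$ is a submersion at $\xi$. So for small $c$, independent of $k$, the change is compensated by a continuous path in $(0,\infty)^S$ starting at $\xi$. Apply Theorem \ref{main}, decreasing $\delta$ if necessary.
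\end{proof}

We shall use twice the following form of Ekedahl's sieve; see \cite{E} and \cite[\S3.2]{Bh}.

\begin{lemma}\label{sieve}
Let $Y$ be a closed subscheme of $\mathbb A^n_\Z$ such that $Y(\C)$ has codimension at least $2$ and $Y(\mathbb F_{\mathsf p})\ne\mathbb F_{\mathsf p}^n$ for all primes $\mathsf p$. Then the points of $\Z^n$ which reduce into $Y$ modulo no prime have positive density in every open cone. In particular they can be chosen in a given open cone and outside a given hypersurface.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ergodic}]
For balls $B_0,B_1$ in a countable base of $\cX$ and $n\geq1$, let $W$ be the set of $g$ for which some solution goes from $\e B_0$ to $\e B_1$, with $\e<1/n$. It is open, by continuous dependence on $g$. Our residual set is the complement of the boundaries of all these sets. It suffices to show that $g\in\overline W$ whenever there are $v_i\in B_i$ with the same three invariants for $g$.

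Let $\xi^0,\xi^1$ be the actions of $v_0,v_1$. Choose a form $\eta_*\notin\R g$ with $\sum\eta_*(k)(\xi^1_k-\xi^0_k)=0$. The functions $1,k_1,\dots,k_d,g,\eta_*$ are independent on $S_0=\{-1,0,1\}^d$. Add the same small constant to $\xi^0$ and $\xi^1$ on $S_0$. Then, with a much smaller error, replace them by positive vectors supported on a large box $S$.

For $d\ge3$ the symmetric matrices of rank at most one have codimension at least $3$. By Lemma \ref{sieve} there are $g_0=\mathrm{const}\cdot A$ and a rational $\eta_0$, as close as we wish to $g$ and $\eta_*$, such that $(A,\eta_0)$ is admissible and $S$ has no right triangle for $A$. A small correction of $\xi^1$ on $S_0$ makes $\xi^1-\xi^0$ orthogonal to $1,k_1,\dots,k_d,g_0,\eta_0$ in $\R^S$, and keeps $\xi^1$ positive.

Inside the affine space where $M,P,K$ are fixed, the spheres $|\xi-\lambda\eta_0|=|\xi^0-\lambda\eta_0|$ converge as $\lambda\to\infty$ to a hyperplane which contains the segment $[\xi^0,\xi^1]$. So for large $\lambda$ the sphere contains a positive path from $\xi^0$ to a point close to $\xi^1$. Theorem \ref{res} and Lemma \ref{avg} give $g_0\pm\e^2\lambda\eta_0\in W$ for small $\e$.
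\end{proof}

\begin{remark}
The rank condition cannot be dropped. If $A$ has rank one modulo $\mathsf p$, then $\langle k,l\rangle\equiv c\,\phi(k)\phi(l)$ for a linear form $\phi$, and \eqref{rs} conserves the mass in each residue class of $\phi$. For $d=2$ the condition means $\det A=1$. This is why we assume $d\ge3$ in Theorem \ref{ergodic}.
\end{remark}

\section{Properties of the resonant set}\label{props}

We write a rectangle $(k_1,k_2,k_3,k_4)$ in cyclic order, and call $\eta(k_1)-\eta(k_2)+\eta(k_3)-\eta(k_4)$ its \emph{detuning}. Let $e_k$ be the basis vector attached to the site $k$. The space of resonances of $S$ is
\[
\cV=\Big\{\nu\in\R^S:\ \sum\nu_j=0,\ \ \sum\nu_j\,j=0,\ \ \sum\nu_j\langle j,j\rangle=0\Big\}.
\]

\begin{proposition}\label{set}
Let $(A,\eta)$ be admissible, let $S$ have no right triangle, and let $\cV\neq0$. There is a finite set $\Lambda\subset\Z^d$ which is the disjoint union of $S$, a set $X$, triangles $(w_r^0,w_r^1,w_r^2)$ indexed by $r\in\cI_1\sqcup\cI_2$, and the further distinct points named in (c), (d), (e) below, with the following properties.

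\smallskip\noindent i) {\bf Rectangles.} $\Lambda$ contains these rectangles:
\begin{itemize}
\item[(a)] \emph{edges} $(w_r^i,w_r^{i+1},a_r^i,b_r^i)$, $i\in\Z/3$, where $a_r^i,b_r^i\in S\cup X$ are not both in $S$;
\item[(b)] \emph{links}, each having two opposite sides which are sides of the triangles;
\item[(c)] a \emph{saddle} $(w,q_w,w',q_w')$ for each vertex $w$ of a triangle;
\item[(d)] two \emph{pendula} $(p_c,q_c,p_c',q_c')$, $c=1,2$;
\item[(e)] two \emph{stems} $(p_c,w_r^0,y_r,y_r')$ and $(p_c',w_r^0,\tilde y_r,\tilde y_r')$ for each $r\in\cI_c$.
\end{itemize}

\noindent ii) {\bf Closure.} Every right triangle in $\Lambda$ lies in one of these rectangles.

\smallskip\noindent iii) {\bf Generation.} For $c=1,2$, the vectors $\rho_r=\sum_i(e_{a_r^i}-e_{b_r^i})\in\Z^{S\cup X}$, $r\in\cI_c$, are linearly independent, and their span contains $\cV$.

\smallskip\noindent iv) {\bf Detunings.} Saddles and pendula have zero detuning. The two stems of a triangle have the same detuning.
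\end{proposition}

The proof is in \S\ref{geo}. Property iii) is analogous to the absence of spurious invariants in discrete kinetic models \cite{Bo}.

\section{A diffusion theorem}\label{dyn}

We prove Theorem \ref{res}. Adding a small constant to all $\xi_j$ preserves the hypotheses, so we may assume $\xi_j>0$. If the path is constant, we use a nearby torus on which the flow is minimal. Otherwise the path lies on a sphere of positive radius in $\xi(0)+\cV$. By polynomial approximation and radial projection we may assume it is real analytic. With $\omega_j=\xi_j-\eta(j)$ we then have
\begin{equation}\label{path}
\dot\xi\in\cV,\qquad\omega\cdot\dot\xi=0,\qquad\omega|_{\cV}\ne0 .
\end{equation}

\subsection{The reduced system}
By closure, $\C^\Lambda$ is invariant under \eqref{rs}. Let $M$ be the total mass. The variables $u=e^{2iMt}U$ satisfy $i\dot u_k=\partial H/\partial\bar u_k$, where
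\[
H=\sum_{k\in\Lambda}\Big(\eta_k|u_k|^2-\frac12|u_k|^4\Big)+4\sum_{\rm rectangles}\re(u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}),\qquad\eta_k=\eta(k).
\]
If $\phi$ has zero alternating sum on all rectangles, the rotation $u_k\mapsto e^{i\phi_kt}u_k$ replaces $\eta_k$ by $\eta_k-\phi_k$. Take $\phi=\eta$ on the pendula. On a stem $(p,w,y,y')$ take $\phi_{y'}=\eta(y')$ and $\phi_y=\eta(y')-\eta(p)$. Take $\phi=0$ elsewhere. By iv), after this rotation $H$ is invariant under the exchange of $p_c$ with $p_c'$ and of the two stems of each triangle. We restrict to the fixed subspace of this exchange, and we denote a site and its amplitude by the same letter.

We now introduce a small parameter $\mu>0$ by substituting $\mu w,\mu w'$ for all the $w,w'$, and $\sqrt\mu\,y_r,\sqrt\mu\,y_r'$ for $y_r,y_r'$. Let $z$ collect the variables $p_c,w,w'$. Write every other variable as $\sqrt{I_k}e^{i\theta_k}$. Let $V_r$ be the Hermitian $3\times3$ matrix with zero diagonal and $(V_r)_{i+1,i}=2u_{a_r^i}\bar u_{b_r^i}$. For $r\in\cI_c$ put $\chi_r=4y_r\bar y_r'$ and $f_r=(\chi_rp_c,0,0)$. For $w=w_r^i$ the equations are
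\begin{equation}\label{eqw}
\begin{aligned}
i\dot w&=\eta_ww+2q_wq_w'\bar w'+(V_rw_r+f_r)_i+O(\mu^2),\\
i\dot w'&=\eta_{w'}w'+2q_wq_w'\bar w+O(\mu^2).
\end{aligned}
\end{equation}
For a pendulum, omitting the index $c$, they are
\begin{equation}\label{eqp}
i\dot p=-|p|^2p+2qq'\bar p+\frac{\mu^2}2\sum_{r\in\cI_c}\bar\chi_rw_r^0,\qquad i\dot q=-|q|^2q+2p^2\bar q',
\end{equation}
and symmetrically for $q'$. For $k\in S\cup X$,
\begin{equation}\label{eqI}
\dot I_k=\mu^2\sum_r w_r^*(\partial_{\theta_k}V_r)w_r,\qquad\dot\theta_k=\omega_k+O(\mu^2),\qquad\omega_k=I_k-\eta_k .
\end{equation}
The $q_w,q_w'$ also satisfy $\dot I_k=O(\mu^2)$, $\dot\theta_k=I_k-\eta_k+O(\mu^2)$. Finally $i\dot y_r=\eta_{y_r}y_r+O(\mu)$ and $\dot y_r'=O(\mu)$. The vector field is polynomial in $\mu$, so it is also defined for $\mu=0$.

Every rectangle has at least two vertices among the $z$. Hence $\cN=\{z=0\}$ is invariant for all $\mu$, and it is foliated by invariant tori $I=\mathrm{const}$. For $\mu>0$ the frequency map is a diffeomorphism, so minimal tori are dense in $\cN$.

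Our reference path of actions $I(s)$ is as follows. It equals $\xi(s)$ on $S$, a constant $\beta$ on $X$, and $1$ on the $y_r,y_r'$. It equals $(\kappa_c,2\kappa_c)$ on the pair $(q_c,q_c')$ and on the pairs $(q_w,q_w')$ of the triangles in $\cI_c$. The parameters are chosen small in the order $\kappa_1,\kappa_2,\beta,\mu$. In particular the sites outside $S$ will contribute less than $\delta/4$ to the norm along all orbits considered. We work in a compact box of actions containing the path in its interior, and thin in the directions outside $S$.

\begin{lemma}\label{flux}
Let $\mu>0$. Along an orbit which converges exponentially to $\cN$ as $t\to\pm\infty$, each action $I_k$ with $k\notin S\cup X$ has the same limit at both ends.
\end{lemma}
\begin{proof}
In the unscaled variables, a rectangle contributes the same quantity, with alternating signs, to $\frac d{dt}|u_k|^2$ at its four vertices. Call the time integral of this quantity its flux. At each site of $z$ the signed fluxes sum to zero. Looking at $w'$, we see that saddles have zero flux. Sum over the three vertices of a triangle: edges and links cancel, so the two equal stem fluxes vanish. Looking at $p_c$, we see that the pendula have zero flux.
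\end{proof}

\subsection{The unperturbed system}
In this subsection and the next, $\mu=0$.

A pendulum has the first integrals $a_1=|q|^2+|p|^2$, $a_2=|q'|^2+|p|^2$ and
\[
F=(|q|^2+|q'|^2)|p|^2+4\re(qq'\bar p^2).
\]
Put $n=|p|^2$. Then $\dot n=4\im(qq'\bar p^2)$, so on $F=0$
\[
\dot n^2=n^2\big[16(a_1-n)(a_2-n)-(a_1+a_2-2n)^2\big].
\]
For $(a_1,a_2)$ near $(\kappa,2\kappa)$ the bracket is positive at $n=0$ and negative at $n=a_1$, with a simple zero in between. Thus there is a homoclinic loop, on which $qq'\ne0$ and $dF\ne0$. Along it $p(t)$ is a unimodular multiple of a translate of a fixed, exponentially decaying function $p_*(t)$, which depends on $a_1,a_2$. The linearization at $p=0$ has the real exponents $\pm\frac12(16a_1a_2-(a_1+a_2)^2)^{1/2}$.

For a saddle put $a=I_{q_w}+I_{q_w'}$, $b=2|q_wq_w'|$ and $v=2q_wq_w'\bar w'/b$. Since the detuning vanishes, \eqref{eqw} becomes
\[
i\dot w=\eta_ww+bv+h,\qquad\dot v=i(a-\eta_w)v+ibw,\qquad h=(V_rw_r+f_r)_i .
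\]
We have $4b^2>a^2$, so the homogeneous system is hyperbolic. The bounded solution is $w=G_wh$, where $G_w$ multiplies $e^{i\sigma t}$ by $G(\sigma+\eta_w)$ and
\[
G(\sigma)=\frac{a-\sigma}{\sigma^2-a\sigma+b^2}.
\]
The operator $G_w$ is bounded and self-adjoint on $L^2(\R)$. Let $G_r$ be the diagonal operator formed by the three $G_w$ of a triangle.

Every edge has a vertex in $X$, so $V_r=O(\sqrt\beta)$. For small $\beta$, the linear system \eqref{eqw} therefore has an exponential dichotomy, and its bounded solution is
\begin{equation}\label{neu}
w_r=\sum_{l\ge0}G_r(V_rG_r)^lf_r .
\end{equation}
The linearization in $z$ is block triangular with hyperbolic diagonal blocks. So $\cN$ is normally hyperbolic, and Appendix \ref{app} applies for small $\mu$.

\subsection{The Melnikov potential}
Fix $c\in\{1,2\}$ and $x=(I,\theta)\in\cN$. Let $\Gamma_\tau$ be the orbit, backward asymptotic to that of $x$ and depending continuously on $\tau$, in which the pendulum $c$ runs through its loop with pulse $p_*(t-\tau)$, the other pendulum is at rest, and $w$ is given by \eqref{neu}. It converges to $\cN$ at both ends. For $r\in\cI_c$ define
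\[
L_r=\int_\R f_r^*w_r\,dt .
\]
This is real, because the operator in \eqref{neu} is self-adjoint. Expand \eqref{neu} into closed walks on the triangle. A walk with winding number $l$ depends on the angles only through $e^{il\rho_r\cdot\theta}$. Also $f_r$ is a unimodular multiple of a fixed function of $t-\tau$. Hence $L_r=L_r(I,\rho_r\cdot(\theta+\omega\tau))$. Write $L_r'$ for the derivative in the second argument. Differentiating \eqref{neu}, we get
\begin{equation}\label{der}
\int w_r^*(\partial_\theta V_r)w_r\,dt=\rho_rL_r',\qquad-2\re\int\dot f_r^*w_r\,dt=(\omega\cdot\rho_r)L_r' .
\end{equation}

\begin{lemma}\label{mel}
There are arbitrarily small $\kappa_1,\kappa_2$ and closed sets $J_1\cup J_2=[0,1]$ with the following property. For all small $\beta$, all $I$ in a neighborhood of $I(J_c)$ and all $r\in\cI_c$, the function $L_r(I,\cdot)$ has a nondegenerate minimum.
\end{lemma}
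\begin{proof}
Take $I=I(s)$. A walk with nonzero winding number uses all three edges, and there are just two such walks of length three. Hence, in $C^2$ with respect to $\psi$,
\[
L_r(I,\psi)=\mathrm{const}+16\prod_i|(V_r)_{i+1,i}|\,\Big(2\re\big(C_re^{i\psi}\big)+o(1)\Big)\qquad\text{as }\beta\to0 .
\]
Here $C_r=C_{\kappa_c}(\sigma_r(s))$, the vector $\sigma_r(s)\in\R^5$ is an affine function of $\xi(s)$ independent of $\kappa_c$, and
\[
C_\kappa(\sigma)=\int\bar p_*\;e^{i\sigma_0t}Ge^{i\sigma_1t}Ge^{i\sigma_2t}Ge^{i\sigma_3t}Ge^{i\sigma_4t}p_*\,dt,
\]
where $p_*$ and the multiplier $G$ correspond to the actions $(\kappa,2\kappa)$.

The function $C_\kappa$ is real analytic, because $p_*$ decays exponentially and $G$ is bounded and holomorphic in a strip. Moreover $C_\kappa(0)=\|G^2p_*\|_{L^2}^2>0$, and scaling gives $C_\kappa(\sigma)=\kappa^{-4}C_1(\sigma/\kappa)$. So for any given $\sigma$ we have $C_\kappa(\sigma)\ne0$ for all but countably many $\kappa$.

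Choose $\kappa_1$ so that $C_r\ne0$ at $s=0$ for all $r\in\cI_1$. By analyticity in $s$, these coefficients have finitely many zeros in $[0,1]$. Choose $\kappa_2$ so that no $C_r$, $r\in\cI_2$, vanishes at those zeros. Let $J_2$ be a small closed neighborhood of the zeros, and $J_1$ the closure of its complement. On $J_c$ the $C_r$, $r\in\cI_c$, are bounded away from zero, and the claim follows for small $\beta$.
\end{proof}

\subsection{The iterative step}
Fix $\kappa_1,\kappa_2,\beta$. Let $D_c$ be a compact neighborhood of $I(J_c)$ on which Lemma \ref{mel} holds and $\omega|_\cV\neq0$. We write $W^s$ for the stable manifold of $\cN$ and $W^u(x)$ for the unstable leaf of $x$. The dimension $n_u$ of the leaf is the codimension of $W^s$.

\begin{proposition}\label{step}
There is $c_0>0$ such that the following holds for small $\mu>0$. Let $I\in D_c$ and $\nu\in\cV$, with $|\nu|\le c_0$ and $\omega(I)\cdot\nu=0$. Then there are a point $x=(I,\theta)$, a closed $n_u$-dimensional box $\mathcal B\subset W^u(x)$ and a compact piece $\mathcal S\subset W^s$ such that:
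\begin{itemize}
\item[(1)] the image of every continuous map on $\mathcal B$ which is close enough to the inclusion meets $\mathcal S$;
\item[(2)] each point of $\mathcal B\cap\mathcal S$ is forward asymptotic to a torus with actions $I+\mu^2\nu+o(\mu^2)$.
\end{itemize}
The remainder is uniform in $I$ and $\nu$, and the orbits in (2) tend to $\Gamma_0$ as $\mu\to0$.
\end{proposition}
\begin{proof}
By iii), $\nu=\sum_{r\in\cI_c}\nu_r\rho_r$. For small $c_0$ there is $\psi_r$ near the minimum of $L_r$ with $L_r'(\psi_r)=\nu_r$ and with $L_r''(\psi_r)$ bounded below by a positive constant. The $\rho_r$ are independent, so we can choose $\theta$ with $\rho_r\cdot\theta=\psi_r$ for all $r\in\cI_c$. Put $\alpha_r=\omega\cdot\rho_r$; these numbers are not all zero. The function
\[
\mathcal M(\tau)=\sum_{r\in\cI_c}\alpha_rL_r'(\psi_r+\alpha_r\tau)
\]
satisfies $\mathcal M(0)=\omega\cdot\nu=0$, and $\mathcal M'\geq\mathrm{const}>0$ on a fixed interval $[-\tau_0,\tau_0]$.

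\emph{Reduction to one equation.} For $\mu=0$ the tangent spaces of $W^u(x)$ and $W^s$ at $\Gamma_0(0)$ meet in a line. Indeed, consider a solution of the variational equation which decays at $-\infty$ and whose $z$ component decays at $+\infty$. Its components along the freely rotating variables and along the resting pendulum vanish. Its component along the active pendulum lies in a one-dimensional space. The dichotomy then determines its components $w,w'$.

For $\mu=0$ the function $F$ of the active pendulum vanishes on $W^s$ and on $W^u(x)$, and $dF\ne0$ at $\Gamma_0(0)$. So there are local coordinates $(F,\zeta,\zeta')$, with $\zeta\in\R^{n_u-1}$, in which a piece $\mathcal S$ of $W^s$ is
\[
\Phi:=F-\varphi_\mu(\zeta')=0,\qquad\Psi:=\zeta-\tilde\varphi_\mu(\zeta')=0,\qquad\text{with }\varphi_0=0,\ \tilde\varphi_0=0 .
\]
By the preceding paragraph $\Psi$ is a submersion on $W^u(x)$. Its zero set there is a curve $X_\mu(\tau)$ which tends to $\Gamma_\tau(0)$ as $\mu\to0$. After decreasing $\tau_0$, let $\mathcal B$ be a small box $|\tau|\le\tau_0$, $|\Psi|\le\mathrm{const}$, in the coordinates $(\tau,\Psi)$ on $W^u(x)$.

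\emph{The splitting.} Let $X_\mu^s(\tau)\in\mathcal S$ have the same $\zeta'$ as $X_\mu(\tau)$. Then $\Phi(X_\mu)=F(X_\mu)-F(X^s_\mu)$. By \eqref{eqp}, $\dot F=\mu^2F_1$, where $F_1$ is a polynomial vanishing on $\cN$. Along $\Gamma_\tau$ we have $\partial_{\bar p}F=2i\dot p+(a_1+a_2)p$, and therefore
\[
F_1=\sum_{r\in\cI_c}\Big(-2\re\big(\overline{\chi_r\dot p}\,w_r^0\big)+(a_1+a_2)\im\big(\overline{\chi_rp}\,w_r^0\big)\Big).
\]
Since $\dot\chi_r=-i\eta_{y_r}\chi_r$, each summand equals $-2\re(\dot f_r^*w_r)$ plus a constant multiple of $\im(f_r^*w_r)$. The latter has integral zero, because $L_r$ is real. By \eqref{der}, $\int F_1\,dt=\mathcal M(\tau)$.

Now integrate $\dot F$ along the past of $X_\mu$ and along the future of $X_\mu^s$. These half orbits converge to $\cN$ exponentially, uniformly in $\mu$, and $F=0$ on $\cN$. Dominated convergence gives
\[
\Phi(X_\mu(\tau))=\mu^2\big(\mathcal M(\tau)+o(1)\big).
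\]
Thus $(\Phi,\Psi)$ has no zero on $\partial\mathcal B$ and has degree $\pm1$ on $\mathcal B$. This proves (1).

At a zero we have $\tau=o(1)$. Integrating \eqref{eqI} in the same way and using \eqref{der}, we find that the actions in $S\cup X$ change by $\mu^2\sum\rho_rL_r'(\psi_r)+o(\mu^2)=\mu^2\nu+o(\mu^2)$. The other actions do not change, by Lemma \ref{flux}. Uniformity follows from compactness of the set of $(I,\nu,\theta)$.
\end{proof}

\subsection{The transition chain}
\begin{proof}[Proof of Theorem \ref{res}]
Fix a small $\mu>0$. Let $\cO_s$ be the set of endpoints of the orbit segments of the reduced system which start within $\delta$ of $v_0$ and satisfy $\dist(u(t),\cT(\xi(s(t))))<\delta$ for some nondecreasing map $s(\cdot)$ onto $[0,s]$. Distances refer to the unscaled variables. The set $\cO_s$ is open. Call $I$ \emph{accessible at $s$} if it is a limit of the actions of points $x_l\in\cN$ with $W^s_\loc(x_l)\cap\cO_s\ne\emptyset$. Clearly $I(0)$ is accessible at $0$.

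Let $s\in J_c$, and let $I$ be accessible at $s$ and close to $I(s)$. Take $\nu,x,\mathcal B,\mathcal S$ as in Proposition \ref{step}. The box $\mathcal B$ is the image, after a bounded time, of a part of $W^u_\loc(x^*)$, where $x^*$ lies on the torus $I$. Since $\cO_s$ is open, we may assume that the $x_l$ lie on minimal tori. So there are arbitrarily large times $T_l$ such that the images of $x_l$ at time $T_l$ converge to $x^*$.

By Lemma \ref{incl} we obtain continuous maps on $\mathcal B$ which converge to the inclusion and whose values lie on forward orbits of points of $\cO_s$. By (1) their images meet $\mathcal S$. A subsequence of the intersection points converges to a point of $\mathcal B\cap\mathcal S$. The orbits through these points stay near the torus $I$, except for one excursion near $\Gamma_0$, along which the actions in $S$ are constant. Hence they stay within $\delta$ of $\cT(\xi(s'))$ for all $s'$ near $s$. By (2), some
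\[
I^+=I+\mu^2\nu+o(\mu^2)
\]
is accessible at $s+h$, for every small $h\ge0$.

Let $\nu(I,s)$ be the orthogonal projection of $\dot\xi(s)$ onto $\cV\cap\omega(I)^\perp$. By \eqref{path} it is smooth near the reference path, and $\nu(I(s),s)=\dot I(s)$. Fix $c_1>0$ with $c_1|\dot\xi|\le c_0$, and let $h=c_1\mu^2$ be the inverse of an integer. Starting from $I^0=I(0)$ and using $c_1\nu(I^l,lh)$ at step $l$, we obtain actions $I^l$, accessible at $lh$, with
\[
I^{l+1}=I^l+h\,\nu(I^l,lh)+o(h).
\]
This is an Euler scheme for $I(s)$. The discrete Gronwall lemma gives $\max_l|I^l-I(lh)|=o(1)$ as $\mu\to0$. So for small $\mu$ the iteration continues up to $lh=1$.

Hence $\cO_1$ meets $W^s_\loc(x)$ for an open set of $x$ with actions near $I(1)$. We choose $x$ so that the frequencies $I_j-\eta(j)-2M$, $j\in S$, of the original variables $U_j$ are rationally independent. The corresponding solution $U$ stays within $\delta$ of $\cT(\xi(1))$ from then on, and it passes within $\delta$ of $v_1$.
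\end{proof}

\section{The construction of the resonant set}\label{geo}

In this section \emph{generic} means outside a proper algebraic subset of the parameter space. We add points in stages, and at each stage we check that no unlisted right angle occurs identically in the new parameters.

\subsection{The wheel of a resonance}

\begin{lemma}\label{wheel}
Let $B\supset S$ be finite and $0\ne\nu\in\cV\cap\Z^S$. There are pairs $(a_r,b_r)$, pairs $(c_r,c_r')$ and triangles $(w_r^0,w_r^1,w_r^2)$ in $\Z^d$, indexed by $r$ in a finite cyclic group, with the following properties. The points $c_r,c_r',w_r^i$ are distinct and outside $B$. The $a_r,b_r$ are points of $S$ or further new points, not both in $S$, and $\sum_r(e_{a_r}-e_{b_r})=\nu$. The quadruples
\begin{equation}\label{rect}
\begin{gathered}
(w_r^0,w_r^1,c'_{r-1},c_{r-1}),\qquad(w_r^1,w_r^2,a_r,b_r),\qquad(w_r^2,w_r^0,c_r,c_r'),\\
(w_r^0,w_r^2,w_{r+1}^1,w_{r+1}^0)
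\end{gathered}
\end{equation}
are rectangles. Every right triangle of the enlarged set lies in $B$ or in one of them.
\end{lemma}

\begin{proof}
\emph{Step 1: the sides.} Write $\nu=\sum_{i\in\Z/m}(e_{j_i}-e_{j_i'})$ with $j_i\ne j_i'$. Then $m\ge2$. For $r=4i+1,\dots,4i+4$ in $\Z/4m$ let $(a_r,b_r)$ be, in this order,
\[
(j_i,x_i),\quad(x_i,j_i'),\quad(z_i',z_i),\quad(z_{i+1},z_i'),
\]
where $x_i,z_i,z_i'$ are free points. Put $s_r=a_r-b_r$ and $\ell_r=\ell_{r-1}+s_r$, with $\ell_0$ free. This is consistent since $\sum s_r=0$. We have $\ell_{4i+2}=\ell_{4i}+j_i-j_i'$. The other $\ell_r$, together with $z_0$, are integer coordinates on the space of parameters.

Let $C_0=B\cup\{x_i,z_i,z_i'\}$. For generic parameters the new points are distinct and belong to no right triangle of $C_0$, and $\{a_r,b_r\}$ is the only pair in $C_0$ parallel to $s_r$. Moreover the $\ell_r$ are pairwise independent, and the triangles $(0,\ell_{r-1},\ell_r)$ have no right angle.

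\emph{Step 2: velocities.} Let $\Pi_r$ be the hyperplane $\langle\cdot,\ell_r\rangle=1$. We claim that for generic parameters there are rational vectors $\sv_r\in\Pi_{r-1}\cap\Pi_r$ and $\sv_r'\in\Pi_r$ such that the following hold. We call these vectors and $0$ the \emph{velocities}.
\begin{itemize}
\item[(V1)] The velocities are distinct and contain no right triangle.
\item[(V2)] The only velocities on $\Pi_r$ are $\sv_r,\sv_{r+1},\sv_r'$.
\item[(V3)] A nonzero velocity is orthogonal to the difference of two distinct points of $C_0$ only if it is some $\sv_r$ and the points are $a_r,b_r$.
\end{itemize}
Parameters and velocities form an affine bundle over the set where consecutive $\ell_r$ are independent. This variety is irreducible, so it suffices to satisfy each condition separately over $\R$.

Fix the even $\ell_r$ generically. Each $\sv_r$ is required to lie on exactly one even hyperplane. We may choose all the $\sv_r$ as independent generic points of their even hyperplanes, and then choose each odd $\ell_r$ so that $\Pi_r$ passes through $\sv_r$ and $\sv_{r+1}$. A right angle at $\sv_r$ is then a nontrivial quadratic condition on $\sv_r$. A right angle at $0$ is also a nontrivial condition, since each hyperplane spans $\R^d$. Now add the $\sv_r'$ one at a time. A right triangle present for all $\sv_r'\in\Pi_r$ would have its apex in $\Pi_r$ and its other leg normal to $\Pi_r$. Then $\sv_r$ or $\sv_{r+1}$ would already complete a right triangle. This gives (V1).

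For (V2), let $l\ne r,r+1$. By varying the odd one of $\ell_{l-1},\ell_l$ we move $\sv_l$ freely in a hyperplane different from $\Pi_r$. Also $\sv_l'$ moves freely in $\Pi_l\ne\Pi_r$ for $l\neq r$. For (V3), note that the linear span of $\Pi_{r-1}\cap\Pi_r$ is $s_r^\perp$, and that of $\Pi_r$ is $\R^d$.

\emph{Step 3: integrality.} Let $\Delta_r$ be the greatest common divisor of the coordinates of $A\ell_{r-1}\wedge A\ell_r$. We claim that the generic integer parameters can be chosen so that the $\Delta_r$ are pairwise coprime.

Let $Y_r=\{A\ell_{r-1}\wedge A\ell_r=0\}$. Over $\C$ these are distinct irreducible proper subvarieties, so $Y=\bigcup_{r\ne l}Y_r\cap Y_l$ has codimension at least $2$. Modulo a prime, the image of $A$ has dimension at least $2$. So we can choose $A\ell_{4i}$ different from $0$ and from $A(j_i'-j_i)$, which makes all the even $A\ell_r$ nonzero. Then we can choose each odd $A\ell_r$ outside the two lines spanned by its neighbors. This point is not in $Y$, and Lemma \ref{sieve} proves the claim.

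Since $a_r-\ell_r=b_r-\ell_{r-1}$, taking squared lengths and summing over $r$ gives
\[
2\sum_r\langle a_r-b_{r+1},\ell_r\rangle=\sum_r\big(\langle a_r,a_r\rangle-\langle b_r,b_r\rangle\big)=\sum_j\nu_j\langle j,j\rangle=0 .
\]
So the equations $n_{r+1}-n_r=\langle a_r-b_{r+1},\ell_r\rangle$ have integer solutions, determined up to a common constant. By the Chinese remainder theorem we choose the constant so that $\Delta_r$ divides $n_r$ for all $r$. The image of $\Z^d$ under $t\mapsto(\langle t,\ell_{r-1}\rangle,\langle t,\ell_r\rangle)$ has index $\Delta_r$ in $\Z^2$. Hence there is $t_r\in\Z^d$ with $\langle t_r,\ell_{r-1}\rangle=\langle t_r,\ell_r\rangle=n_r$.

Let $N$ be a large multiple of the denominators of the velocities, and set
\begin{gather*}
w_r^1=b_r+t_r+N\sv_r,\qquad w_r^2=a_r+t_r+N\sv_r,\qquad w_r^0=w_r^1-\ell_{r-1}=w_r^2-\ell_r,\\
c_r'=a_r+t_r+N\sv_r',\qquad c_r=c_r'-\ell_r .
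\end{gather*}
Then $t_r+N\sv_r\perp s_r$, and the points $w_r^2,w_{r+1}^1,c_r'$ have the same scalar product with $\ell_r$. So the quadruples \eqref{rect} are rectangles.

\emph{Step 4: no other right triangles.} As $N$ varies, the points move in rigid clusters: $C_0$, the triangles, and the pairs $\{c_r,c_r'\}$, with velocities $0,\sv_r,\sv_r'$. A right triangle which occurs for a large $N$ occurs for all $N$. Let it have apex $k$ and other vertices $k',k''$, and suppose that it is not in $B$. By Step 1 it is not contained in one cluster.

The coefficient of $N^2$ in $\langle k'-k,k''-k\rangle$ vanishes. By (V1), we may assume that $k$ and $k'$ are in the same cluster. The coefficient of $N$ also vanishes, so $k'-k$ is orthogonal to the difference of the velocities of $k''$ and $k$. There are three cases.
\begin{itemize}
\item If $k,k'\in C_0$, then by (V3) they are $a_r,b_r$, and $k''$ is in the triangle $r$.
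\item If $k,k'$ form the side $s_r$ of the triangle $r$, then $k''\in C_0$ by (V3).
\item If $k,k'$ lie in a triangle or in a pair and $k'-k=\pm\ell_r$, then by (V2) $k''$ lies in the triangle $r$, the triangle $r+1$ or the pair $r$.
\end{itemize}
In each case the cluster of $k''$ contains the side $(\hat k,\hat k')$ opposite to $(k,k')$ in a rectangle \eqref{rect}, and $\langle\hat k'-\hat k,k''-\hat k\rangle=0$. That side belongs to no right triangle of its own cluster. Hence $k''=\hat k$.
\end{proof}

\subsection{Saddles, pendula and stems}
\begin{proof}[Proof of Proposition \ref{set}]
Choose an integer basis of $\cV$. Starting from $B=S$, apply Lemma \ref{wheel} successively to each basis vector to obtain the triangles of $\cI_1$. Do so once more to obtain $\cI_2$. Call the resulting set $B_1$, and let $X$ consist of its new points other than the vertices of the triangles. This gives (a) and (b). In a wheel,
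\[
\rho_r=(e_{c'_{r-1}}-e_{c_{r-1}})+(e_{a_r}-e_{b_r})-(e_{c_r'}-e_{c_r}),\qquad\sum_r\rho_r=\nu .
\]
Looking at the sites $c_r$, we see that a linear relation among the $\rho_r$, $r\in\cI_c$, has constant coefficients on each wheel. It is then a relation among the basis vectors. This proves iii).

\emph{Saddles.} Choose $e,e'\in\Z^d$ with $\langle e,e'\rangle=\eta(e,e')=0$, neither of them orthogonal to a nonzero difference $D$ of points of $B_1$. If $\eta=0$, take $e$ generic and then $e'$ generic in $e^\perp$. Otherwise put $E=A^{-1}\eta_0$ and take $e'$ generic in $\{e,Ee\}^\perp$. This works for generic $e$ unless $D\wedge e\wedge Ee=0$ identically in $e$. In that case $E$ would equal a scalar modulo $\R D$. It would then have an eigenvalue of multiplicity at least $d-1\ge2$, which is excluded.

For each vertex $w$ of a triangle add
\[
q_w=w+N_we,\qquad q_w'=w+N_w'e',\qquad w'=w+N_we+N_w'e',
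\]
with independent generic integers $N_w,N_w'$. The legs of any triple have the form $D_i+\lambda_ie+\lambda_i'e'$, $i=1,2$. Here $D_i$ is a difference of points of $B_1$, $\lambda_i$ is linear in the $N_w$, and $\lambda_i'$ is linear in the $N_w'$. Suppose that the legs are identically orthogonal and the triple is not in $B_1$. By symmetry we may assume $\lambda_1\ne0$. The quadratic terms give $\lambda_2=0$, and the linear terms then give $D_2=0$. So $\lambda_2'\ne0$, and in the same way $\lambda_1'=0$ and $D_1=0$. Thus the triple lies in one saddle.

\emph{Pendula.} Add successively two generic translates of $(0,e,e+e',e')$. For a triple meeting both the old set and the translate, the scalar product of the legs is a nonconstant function of the translation, so no other right triangle appears. Generically, each line joining some $p_c$ or $p_c'$ to some $w_r^0$ contains no third point. If $\eta\ne0$, its direction is generically not an eigenvector of $E$.

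\emph{Stems.} Let $(p,w)$ be a pair which is to receive a stem. It is not yet a leg of any right triangle. So the two hyperplanes orthogonal to $p-w$ through $p$ and through $w$ contain no other point of the current set. Add $y=w+t$ and $y'=p+t$, with $t$ generic in $(p-w)^\perp$.

Consider a right triangle which contains a new point and is present for all $t$. Its apex and one other vertex are both old or both new, since otherwise the term $\langle t,t\rangle$ appears. If they are new, the third vertex lies on one of the two hyperplanes, so it is $p$ or $w$. If they are old, their difference is parallel to $p-w$ and the apex lies on one of the hyperplanes, so they are $p$ and $w$. In both cases the triangle lies in the stem. The line of any remaining pair meets each of the two hyperplanes in at most one point, so it generically avoids $y$ and $y'$. We can therefore continue with the next pair. This finishes the proof when $\eta=0$.

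If $\eta\ne0$, the parameters $t_1,t_2$ of the two stems at $w$ must also satisfy $\lambda_1(t_1)=\lambda_2(t_2)$, where $\lambda_1=\eta_0(\cdot,w-p_c)$ and $\lambda_2=\eta_0(\cdot,w-p_c')$. These rational linear forms are nonzero on their hyperplanes. We must check that the polynomials which we required not to vanish remain nonzero under this constraint. This is clear for those which depend on only one $t_i$. The others have one of the leading terms
\[
\langle t_1,t_2\rangle,\qquad\langle t_1,t_1-t_2\rangle,\qquad\langle t_2,t_2-t_1\rangle,\qquad\langle t_1-t_2,t_1-t_2\rangle .
\]
None of these is divisible by $\lambda_1-\lambda_2$. For the last three this is because $\langle t_i,t_i\rangle$ is irreducible over $\R$ in dimension $d-1\ge2$. The first is nonzero, and setting $t_1=0$ and $t_2=0$ in turn shows that its cofactor would vanish. This gives iv).
\end{proof}

\appendix
\section{Normal hyperbolicity}\label{app}

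Consider a smooth system, depending smoothly on $\mu$, of the form
\[
\dot I=O(|z|^2),\qquad\dot\theta=\omega(I,\mu)+O(|z|^2),\qquad\dot z=\mathcal A(I,\theta,\mu)z+O(|z|^2),
\]
with $I$ in a compact box. Assume that for $\mu=0$ the linear equation for $z$ has a uniform exponential dichotomy, with $n_u$ unstable directions, along the orbits of $\cN=\{z=0\}$. The boundary of the box plays no role: $I$ is constant on $\cN$, and the system can be extended periodically in $I$ from any smaller box.

The derivative of the flow $\phi^t$ on $\cN$ grows at most linearly, so $\cN$ is normally hyperbolic to every order. By \cite{F,HPS} the following holds for small $\mu$. The manifold $\cN$ has a local stable manifold of codimension $n_u$. It is fibered by leaves $W^s_\loc(x)$, whose points converge to the orbit of $x$ at a uniform rate $e^{-\lambda t}$. There are likewise unstable leaves $W^u_\loc(x)$, of dimension $n_u$. These objects are $C^2$ jointly in $x$ and $\mu$.

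We need only the $C^0$ form of the inclination lemma; see \cite{CW,Sa} for stronger versions.

\begin{lemma}\label{incl}
Let $X\in W^s_\loc(x)$. For large $T$ and each $Y\in W^u_\loc(\phi^Tx)$ there is an orbit on $[0,T]$, depending continuously on $Y$, which is $o(1)$ close to the orbit starting at $X$ on $[0,T/2]$, and to the orbit ending at $Y$ on $[T/2,T]$. The convergence as $T\to\infty$ is uniform in $Y$.
\end{lemma}
\begin{proof}
The two half orbits differ by $O(e^{-\lambda T/2})$ near time $T/2$. Joining them with a cutoff gives an approximate solution with an error of that size. If the local leaves are small, its variational equation is a small perturbation of the one along the orbit of $x$. For a small $\gamma\in(0,\lambda/8)$, the latter has an exponential dichotomy after conjugation by $e^{-\gamma t}$. So the linearized operator has a right inverse of norm $O(e^{\gamma T})$ on $[0,T]$, continuous in $Y$. The contraction principle gives a true orbit at distance $O(e^{(\gamma-\lambda/2)T})$.
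\end{proof}

\end{document}
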